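\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{para}[thm]{}

\newcommand{\si}{\sigma}
\newcommand{\alg}{^{\rm alg}}
\newcommand{\perf}{^{\rm perf}}
\newcommand{\fix}{\operatorname{Fix}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title{Limited orbits and descent in algebraic dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

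\section*{Introduction}

This paper removes the orthogonality and primitivity hypotheses from the descent theorems of Chatzidakis and Hrushovski \cite[3.2, 3.3]{CH2}, and identifies the obstruction to descent which then appears. One consequence is the dynamical Northcott theorem for arbitrary polarised endomorphisms over function fields of any characteristic.

A set is \emph{limited over} a field $E$ if it lies in a function field over $E\alg$ and has bounded height there. For difference fields we prove:

\bigskip\noindent
{\bf Theorem \ref{fields}.} {\em Let $k\subset K$ be fields on which $\si$ is the identity, with $K/k$ regular, and let $L\supset k$ be a difference field linearly disjoint from $K$ over $k$. Let $a$ be a tuple in $LK$ such that $M=K(a)_\si$ has finite transcendence degree over $K$, and put $E=M\cap L$. Then $\{\si^n(a):n\ge0\}$ is limited over $E$, and $EK$ is separably closed in $M$.}

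\bigskip
If $tp(a/K)$ is hereditarily orthogonal to $\fix(\si)$, as is assumed in \cite{CH2}, this forces $M/EK$ to be purely inseparable. For rational maps it leads to a classification. We write $AD_K$ for the category of varieties over $K$ with a dominant rational self-map.

\bigskip\noindent
{\bf Theorem \ref{main}.} {\em Let $k\subset K$ be algebraically closed, and let $(V,\phi)\in AD_K$ have no non-constant invariant rational function. The following are equivalent:
\begin{itemize}
\item[\rm(a)] some iterate $(V,\phi^n)$ is dominated by an object of $AD_k$;
\item[\rm(b)] $(V,\phi)$ has a limited generic orbit;
\item[\rm(c)] $(V,\phi)$ is constructibly isomorphic to $(P_K/H,\psi)$, where $P$ is a principal bundle under an algebraic group $G$ and $\psi$ is a dominant constructible self-map of $P$ commuting with $G$, all defined over $k$, and $H$ is an algebraic subgroup of $G_K$.
\end{itemize}
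When they hold, $(V,\phi)$ is an affine tower over some $(V_0,\phi_0)\in AD_k$.}

\bigskip
Condition (b) is defined in \ref{lgo}. Over a function field it holds as soon as one point has a Zariski dense orbit of bounded height. In characteristic $0$ the last assertion says that $\phi$ is birationally conjugate to a map
$$(w,v_1,\dots,v_s)\mapsto(\phi_0(w),\,A_1v_1+b_1,\,\dots,\,A_sv_s+b_s)$$
of $V_0\times\mathbb A^m$, where the matrix $A_i$ and the vector $b_i$ are rational in $w,v_1,\dots,v_{i-1}$. So the variety always descends birationally, and only the $A_i$ and $b_i$ can involve $K$.

For polarised maps there are no affine layers, and the descent can be made biregular. This gives:

\bigskip\noindent
{\bf Theorem \ref{northcott}.} {\em Let $K_0$ be a function field over an algebraically closed field $k$, let $K=K_0\alg$, and let $(X,f)$ be polarised over $K_0$, with canonical height $\hat h$. For each $D\ge1$ there are $\eps>0$, integers $N,m\geq 1$, and finitely many polarised $(X_j,f_j)$ over $k$, with finite, generically injective morphisms $\pi_j:(X_j,f_j)_K\to(X,f^m)_K$, such that
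$$[K_0(x):K_0]\le D\ \hbox{ and }\ \hat h(x)<\eps\quad\Longrightarrow\quad f^N(x)\in\bigcup\nolimits_j\pi_j(X_j(k)).$$
In particular these points have canonical height $0$.}

\bigskip
We comment on the relation to earlier work.

\smallskip
{\bf 1.} Theorem 3.3 of \cite{CH2} treats primitive maps of degree $>1$, and leaves open whether the descended map can be taken rational. Corollary \ref{geom} shows that it can. Chatzidakis \cite{C} later used the canonical base property to obtain, without primitivity, a quotient over $k$ of the same topological degree. The model-theoretic statement behind this, announced in \cite{CH2}, is that the fibre is almost internal to $\fix(\si)$. Theorem \ref{fields} is a sharper form of that statement, with a proof which uses neither the canonical base property nor the trichotomy. The classification and the affine tower of Theorem \ref{main} appear to be new in every characteristic. The group $G$ is a binding group, and its definition follows Kamensky and Moosa \cite{KM}, who work in characteristic $0$; see also \cite{CH1,BMS}.

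\smallskip
{\bf 2.} The Northcott property over function fields is due to Baker \cite{B} for $\mathbb P^1$, and to \cite{CH1,CH2} for primitive maps. Gauthier and Vigny \cite{GV} described the $K_0$-points of height $0$ for all polarised maps in characteristic $0$, and Zhang \cite{Z} proved the height gap for $\mathbb P^n$ over complex function fields. Theorem \ref{northcott} includes positive characteristic, and points of bounded degree.

\smallskip
{\bf 3.} In Theorem \ref{main}, neither the affine layers nor the hypothesis on invariants can be dropped (\ref{sharp}). Purely inseparable maps cannot be avoided either. Example \ref{example} is a separable endomorphism of $\mathbb P^2$ which is not even birationally isotrivial, although its points of height $0$ are dense. Thus the theorem of \cite{GV} does not hold verbatim in characteristic $p$.

\bigskip
Section 1 fixes notation and lists the results we quote. Section 2 proves Theorem \ref{intersect}, which involves no dynamics: a set which is limited over several fields is limited over their intersection. Section 3 deduces the descent theorems, and Section 4 treats polarised maps.

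\section{Preliminaries on limited sets}

\begin{para}{\bf Notation and conventions.}
All fields are small subfields of a large algebraically closed field $\Omega$. Free means algebraically independent. The letter $q$ denotes a power of the characteristic $p$, or $1$ in characteristic $0$. Difference fields need not be inversive, tuples are finite, and $K(a)_\si=K(\si^n(a):n\ge0)$.

Varieties are geometrically integral, except that algebraic groups and principal bundles may be disconnected. Algebraic groups are smooth. Morphisms in $AD_K$ are dominant equivariant rational maps. For $(V,\phi)\in AD_K$ we make $K(V)$ a difference field by $\si=\phi^*$. We call $(V,\phi)$ \emph{primitive} if each of its quotients has dimension $0$ or $\dim V$. A \emph{constructible} map is a generically defined map which is definable in the field $\Omega$. Thus a constructible isomorphism is an isomorphism of the perfect hulls of the function fields, and is birational in characteristic $0$.
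\end{para}

\begin{para}\label{limited}{\bf Limited sets.}
A set $S\subset\Omega$ is \emph{limited over} $E$ if there is a finite-dimensional $E\alg$-subspace $B\subset\Omega$ such that each element of $S$ is a quotient of two elements of $B$. A set of tuples is limited if the set of their coordinates is. The image of a limited set under a fixed rational map is limited.

Suppose $E=E\alg$ and $S\subset F$, where $F/E$ is finitely generated with transcendence basis $u$. Applying $F$-linear forms to $B$, we may take $B\subset F$. It is classical that the following are equivalent:
\begin{itemize}
\item[(i)] $S$ is limited over $E$;
\item[(ii)] the polar divisors of the elements of $S$, on a normal projective model of $F$, have bounded degree;
\item[(iii)] for some $N$, each $x\in S$ satisfies an equation $Q(u,x)=0$, with $Q\ne0$ a polynomial over $E$ of degree $\le N$.
\end{itemize}
(For (iii)$\Rightarrow$(i), let $Q_0(u)$ be the leading coefficient in $x$. Both $Q_0(u)$ and $Q_0(u)x$ are sections of $\cO(N)$ on the normalisation in $F$ of the projective space with coordinates $u$.) Likewise, rational maps from a fixed projective variety to $\mathbb P^n$ have graphs of bounded degree if and only if their coordinates form a limited set.
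\end{para}

\begin{para}\label{lgo}{\bf Limited generic orbits.}
Let $k\subset K$ be algebraically closed. We say that $(V,\phi)\in AD_K$ has a \emph{limited generic orbit} if, for a generic $a$ of $V$ over $K$, the set $\{\phi^n(a):n\ge0\}$ is limited over an algebraically closed field $L$ with $L\cap K=k$. This happens in two situations.

(1) Some $(V,\phi^m)$ is dominated, through $g$, by a system $(Y,\psi)$ over a field $k_1\supset k$ with $k_1\alg\cap K=k$; for instance $k_1=k$. Take $b\in Y$ generic over all the data, $L=k_1(b)\alg$ and $a=g(b)$. Then $\phi^{mn+i}(a)=\phi^ig(\psi^n(b))$, with $\psi^n(b)\in Y(L)$.

(2) $K$ is the algebraic closure of a function field $K_0/k$, and there is $c$ with the following property. For every $n$, the points $x$ of degree $\le c$ over $K_0$, such that $x,\phi(x),\dots,\phi^n(x)$ are defined and have height $\le c$, are Zariski dense. Indeed, let $u$ be a transcendence basis of $K_0/k$. In a suitable ultrapower $(K^*,k^*)$ there is a generic $a$ of $V$ over $K$ such that the coordinates of all $\phi^n(a)$ satisfy equations of bounded degree over $k^*$, as in (iii). They lie in one finite extension of $k^*(u)$, so we can take $L=k^*$.
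\end{para}

\begin{para}\label{caso}{\bf Orbits and invariants.}
Let $M$ be a difference field with fixed field $C$, and let $y_1,\dots,y_m\in M$ be linearly independent over $C$. Then the sequences $(\si^n(y_i))_n$ are linearly independent over $M$, and hence over $\Omega$. Otherwise, take a shortest relation $\sum c_i\si^n(y_i)=0$ valid for all large $n$, with one coefficient equal to $1$. Applying $\si$ and subtracting shows that all $c_i\in C$, a contradiction.

Two consequences will be used. First, $M$ is linearly disjoint over $C$ from the fixed field of any difference field extension. Second, taking monomials for the $y_i$, the Zariski closure of the orbit of a tuple $a\in M$ is the locus of $a$ over $C$.
\end{para}

\begin{para}\label{facts}{\bf Three facts.}

(1) Let $K/k$ be regular and $k\subset E\subset L$, with $L$ free from $K$ over $k$. Every subfield of $LK$ which is a separable algebraic extension of $EK$ has the form $E'K$ with $E\subset E'\subset L$. Indeed it lies in $E\alg K$, since $L\alg K/E\alg K$ is regular, and Galois theory applies \cite[2.6(a)]{CH2}.

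(2) A non-trivial valuation of a function field $F/A$, trivial on $A$, is \emph{divisorial} if its residue field has transcendence degree $tr.deg(F/A)-1$. Its restriction to a subextension is trivial or divisorial. Let $(\cO,\fm)$ be the local ring of a non-generic scheme point of a smooth variety over $A$. The $\fm$-adic order $\ord$ is divisorial. By Izumi's theorem \cite{HS}, if $v$ is divisorial and centred at $\fm$, then $v\le c\cdot\ord$ on $\cO$ for some constant $c$.

(3) For a morphism $(V,\phi)\to(W,\theta)$, the dynamical degrees satisfy $\lambda_i(\phi)=\max_j\lambda_{i-j}(\theta)\lambda_j(\phi,V/W)$ in any characteristic \cite[Theorem 4]{D}. One calls $\phi$ \emph{cohomologically hyperbolic} if $\max_i\lambda_i(\phi)$ is attained only once; polarised maps and H\'enon maps are examples. By the formula, such a map has no non-constant invariant function. Moreover, if its generic orbit is limited over $K(W)$, then all the relative degrees $\lambda_j(\phi,V/W)$ are $1$, and so $\dim W=\dim V$.
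\end{para}

\begin{para}\label{groups}{\bf Algebraic groups.} Let $k\subset K$ be algebraically closed.

(1) A group which is type-definable over $k$ in $\Omega$ is definable, and is definably isomorphic to an algebraic group over $k$ \cite[Chapters 4, 5]{P}.

(2) A rational action of an algebraic group is birational to a regular action. If the invariant rational functions are constant, there is a dense orbit \cite[Theorems 1, 2]{Ro}.

(3) If $G$ has no non-trivial connected normal unipotent subgroup, then $G^0=SG'$. Here the connected centre $S$ of $G^0$ is semi-abelian and $G'=[G^0,G^0]$ is semisimple. This follows from the structure theorems of Chevalley and Rosenlicht \cite{Ro}.

(4) Let $G$ be a possibly disconnected reductive group over $k$. For a cocharacter $\lambda$, let $P_\lambda$ be the group of those $g$ for which $\lim_{z\to0}\lambda(z)g\lambda(z)^{-1}$ exists. An algebraic subgroup of $G_K$ which lies in no proper $P_\lambda$ is conjugate to a subgroup defined over $k$. See Martin \cite[\S10]{M}. In characteristic $0$ such a subgroup is reductive, and the result goes back to Richardson \cite{Ri}.
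\end{para}

\section{From curves to fibrations}

Geometrically, this section shows that functions of bounded degree on covering families of curves have bounded degree on the subvarieties which these curves connect. The use of chains comes from Campana \cite{Ca} and Koll\'ar, Miyaoka and Mori \cite{KMM}. The propagation of multiplicities along them is an idea of Nadel \cite{N}.

\begin{para}\label{chains}{\bf Chains.}
Until Theorem \ref{intersect}, $k$ is algebraically closed and $M/k$ has finite transcendence degree $e>0$. We are given a family $\cF$ of algebraically closed fields $L\supset k$ such that each $ML/L$ is the function field of a curve, and such that $M\cap\bigcap_{L\in\cF}L=k$.

A \emph{point} is a $k$-embedding $\alpha:M\to\Omega$. Any two points are conjugate under $\Aut(\Omega/k)$. A \emph{chain} consists of points $\alpha_0,\dots,\alpha_n$, fields $L_i\in\cF$, and embeddings $\beta_i,\gamma_i$ of $F_i=ML_i$ into $\Omega$ $(1\le i\le n)$, chosen successively as follows:
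\begin{itemize}
\item $\beta_i$ extends $\alpha_{i-1}$, and its image is free over $\alpha_{i-1}(M)$ from the compositum of the earlier images;
\item $\gamma_i$ agrees with $\beta_i$ on $L_i$, and its image is free over $\beta_i(L_i)$ from the compositum of the earlier images, including $\beta_i(F_i)$;
\item $\alpha_i$ is the restriction of $\gamma_i$ to $M$.
\end{itemize}
A chain can be prolonged using any member of $\cF$. We put $A=\alpha_0(M)\alg$.
\end{para}

\begin{lem}\label{connect}
There is a chain for which $\alpha_n(M)$ is free from $A$ over $k$.
\end{lem}

\begin{proof}
The kernel of the map $A\otimes_kM\to\Omega$ given by $\alpha_n$ generates a prime ideal $I$ of $\Omega\otimes_kM$, which we call the ideal of the chain. Its dimension, meaning the transcendence degree of the quotient over $\Omega$, is $tr.deg(A\alpha_n(M)/A)\le e$. Nested primes of the same dimension are equal. Prolonging the chain can only shrink $I$, because $\gamma_{n+1}$ specialises to $\beta_{n+1}$ over $A$. Call a chain maximal if the dimension of its ideal is as large as possible. Any prolongation of a maximal chain is then maximal, with the same ideal.

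Take a maximal chain from $\alpha_0$ to $\alpha_n$, with ideal $I$, and any maximal chain starting at $\alpha_n$, with ideal $I'$. Move the second by an automorphism over $\alpha_n(M)\alg$ so that it is free from the first over this field. This does not change $I'$, and the second chain now prolongs the first. Hence $I\subset I'$, and so $I=I'$. Thus all maximal chains starting at $\alpha_n$ have the same ideal. By conjugation this holds for every point $\alpha$; call the ideal $I(\alpha)$. We have also shown that $I(\alpha_0)=I(\alpha_n)$ for the two ends of a maximal chain.

Consider the coefficients of the reduced echelon basis of the $\Omega$-space $I(\alpha)$, with respect to a fixed well-ordered $k$-basis of $M$. They are fixed by $\Aut(\Omega/\alpha(M))$. So each has the form $\alpha(z)$, with $z\in M\perf$ independent of $\alpha$. Prolong a maximal chain by one step, using $L\in\cF$. Then $I(\alpha_{n+1})=I(\alpha_n)$, so $\gamma_{n+1}(z)=\beta_{n+1}(z)$, and freeness gives $z\in L$. As $L$ is arbitrary, $z\in k$. The proper ideal $I(\alpha)$ is therefore spanned by elements of the field $M$, and is zero.
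\end{proof}

Fix such a chain. Given a finitely generated $M_1\subset M$ with $M/M_1$ algebraic, we can choose finitely generated fields $k\subset L_i^0\subset L_i$ and smooth projective curves $\Gamma_i$ over $L_i^0$ whose function fields $F_i^0$ satisfy $M_1\subset F_i^0$ and $F_i^0L_i=F_i$. The next lemma is needed only for difference fields which do not come from rational maps.

\begin{lem}\label{fg}
$M$ is finitely generated over $k$.
\end{lem}

\begin{proof}
Let $M_s$ be the separable closure of $M_1$ in $M$. By \ref{facts}(1), $F_i^0M_s=F_i^0L_i'$ for some $L_i'\subset L_i$. Since $\beta_i$ and $\gamma_i$ agree on $L_i'$,
$$\alpha_i(M_s)\subset\gamma_i(F_i^0)\,\beta_i(L_i')\subset\gamma_i(F_i^0)\,\beta_i(F_i^0)\,\alpha_{i-1}(M_s).$$
So $\alpha_n(M_s)$ lies in a finitely generated extension of $A$. It is linearly disjoint from $A$ over $k$, and hence $M_s/k$ is finitely generated. We may now assume that $p>0$ and that $M/M_1$ is purely inseparable.

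Put $A_0=A$, $A_i'=A_{i-1}\beta_i(F_i^0)$ and $A_i=A_i'\gamma_i(F_i^0)$. Starting from the trivial valuation on $A$, we build a valuation $v$ on these fields which is trivial on each $\beta_i(F_i^0)$ and $\gamma_i(F_i^0)$. To pass from $A_{i-1}$ to $A_i'$, take the Gauss extension on a transcendence basis of $\beta_i(F_i^0)$ over $\alpha_{i-1}(M_1)$, and then any extension. Next let $t$ be a separating element of $F_i^0/L_i^0$, with Hasse derivatives $\partial^{(j)}$, and let $\delta=\gamma_i(t)-\beta_i(t)$. Taylor expansion embeds $A_i$ in $A_i'((\delta))$, by
$$\gamma_i(y)=\sum\nolimits_j\beta_i(\partial^{(j)}y)\,\delta^j .$$
The rule $v(\sum c_j\delta^j)=\min_j(v(c_j)+j)$ is a valuation on the ring of series with $v(c_j)$ bounded below, and so defines $v$ on $A_i$. Each field in this tower is finite over a Gauss extension of the preceding one, and the values are rational. Hence $v$ is divisorial on $A_n/A$.

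For $y\in M_1$ we have $v(\alpha_n(y)-\alpha_0(y))\ge1$. If $y\in M_1\cap M^q$, then $\partial^{(j)}y=0$ for $0<j<q$ at every step, so this value is at least $q$. Embed $A\otimes_kM_1$ in $A_n$ by $\alpha_n$. Then $v$ is centred at the maximal ideal defined by $\alpha_0$. By Izumi's theorem there is $q>1$ such that $1\otimes y-\alpha_0(y)\otimes1$ has order $\ge2$ there for all $y\in M_1\cap M^q$. This means $dy=0$ in $\Omega^1_{M_1/k}$. Thus $M_1\cap M^q\subset M_1^p$, which gives $M\subset M_1^{1/q}$.
\end{proof}

From now on we take $M_1=M$.

\begin{lem}\label{zero}
There is a constant $c$ with the following property. Let $U\subset M$ be a $k$-subspace and $d\ge1$. Suppose that for each $i$ we have $U\subset H^0(\Gamma_i,\Delta_i)$, for an effective divisor $\Delta_i$ of degree $\le d$. Then $\dim_kU\le cd^e$.
\end{lem}

\begin{proof}
Each $\alpha_i$ defines a prime of $A\otimes_kM$, and $\beta_i,\gamma_i$ define primes of $A\otimes_kF_i^0$. The localisations are local rings of smooth varieties over $A$; write $\ord_{\alpha_i}$, etc., for their orders. We claim that for $0\ne s\in A\otimes_kU$,
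$$\ord_{\alpha_{i-1}}s\ \le\ \ord_{\beta_i}s\ \le\ \ord_{\gamma_i}s+d\ \le\ c_i\ord_{\alpha_i}s+d,$$
with $c_i$ depending only on the chain. The first inequality holds for any local homomorphism. The last is Izumi's theorem, applied to the restriction of $\ord_{\gamma_i}$.

For the middle one, drop the index $i$. Let $(\cO,\fm)$ be the localisation of $A\otimes_kL^0$ at the prime defined by $\beta$, and let $\kappa$ be its residue field. Then $\beta$ and $\gamma$ are points of the closed fibre $\Gamma_\kappa$ of the smooth $\cO$-curve $\Gamma\otimes_{L^0}\cO$. Both lie outside $\Delta$, and $\gamma$ is the generic point of $\Gamma_\kappa$. Let $m$ be maximal with $s\in\fm^m\otimes_{L^0}H^0(\Gamma,\Delta)$. The initial term of $s$ is a non-zero form of degree $m$ in regular parameters of $\cO$, with coefficients in $H^0(\Gamma_\kappa,\Delta)$. So $\ord_\gamma s=m$. A non-zero coefficient vanishes to order at most $d$ at $\beta$, and the parameters of $\cO$ are part of a regular system of parameters at $\beta$. So $\ord_\beta s\le m+d$, which proves the claim.

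By Lemma \ref{connect}, $\ord_{\alpha_n}s=0$. Hence $\ord_{\alpha_0}s\le c'd$ for a fixed integer $c'$. The local ring at $\alpha_0$ has dimension $e$ and residue field $A$, so $\dim_kU\le\binom{c'd+e}{e}$.
\end{proof}

\begin{thm}\label{intersect}
Let $M$ be a field, $\cF$ a family of algebraically closed fields, and $E=M\cap\bigcap_{L\in\cF}L$. Assume that $M=E(S)$ has finite transcendence degree over $E$, and that $S$ is limited over each $L\in\cF$. Then $S$ is limited over $E$.
\end{thm}

\begin{proof}
We may close $\cF$ under $\Aut(\Omega/M)$. If $x\in M\alg$ lies in every $L\in\cF$, then so do its conjugates over $M$, and its minimal polynomial has coefficients in $E$. So we may replace $E$ by $k=E\alg$ and $M$ by $Mk$, and assume $M\ne k$.

Each $ML/L$ is finitely generated. If $t_1,\dots,t_r$ is a transcendence basis, replace $L$ by the $r$ fields $L(t_j:j\ne l)\alg$, whose intersection is $L$; if $r=0$, discard $L$. We are now in the situation of \ref{chains}.

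By Lemma \ref{fg}, $M/k$ is finitely generated. Let $u=(u_1,\dots,u_e)$ be a transcendence basis. The elements of $S$ have bounded degree on the curves $\Gamma_i$. For $x\in S$, Lemma \ref{zero} shows that the monomials of degree $\le N$ in $u,x$ span a space of dimension $O(N^e)$, uniformly in $x$. There are $\binom{N+e+1}{e+1}$ such monomials. So they are dependent for some $N$ not depending on $x$, and \ref{limited}(iii) holds.
\end{proof}

\section{Descent}

\begin{prop}\label{core}
Let $M=k(a)_\si$ have finite transcendence degree over a field $k$ on which $\si$ is the identity. Suppose that the orbit of $a$ is limited over an algebraically closed field $L\supset k$. Then it is limited over the difference field
$$E=\{x\in M:\si^n(x)\in L\hbox{ for all }n\ge0\},$$
which is algebraically closed in $M$.
\end{prop}

\begin{proof}
Extend $\si^n$ to an automorphism $\tau_n$ of $\Omega$. It maps the orbit into itself, so the orbit is limited over $\tau_n^{-1}(L)$. Apply Theorem \ref{intersect} to these fields.
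\end{proof}

\begin{lem}\label{internal}
Let $E\subset M=E(a)$ be difference fields, with $M/E$ regular and $E/\si(E)$ algebraic. Assume that the orbit of $a$ is limited over $E$. Let $E(a_1,\dots,a_r)$ be the fraction field of the $r$-th tensor power of $M$ over $E$, and let $C_r$ be its fixed field. Then:
\begin{enumerate}
\item $M=E(\si(a))$;
\item for large $r$, $a_r$ is algebraic over $C_r(a_1,\dots,a_{r-1})$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By regularity, $[M:E(\si^n(a))]=[M:E(\si(a))]^n$. The left side is bounded, by B\'ezout's theorem.

(2) There are a rational map $R$ over $E\alg$, an integer $c$, and $c$-tuples $z_n$ in $E\alg$ such that $\si^n(a)=R(z_n,a)$ for all $n$. The orbit of $(a_1,\dots,a_r)$ therefore lies in the image of $z\mapsto(R(z,a_j))_j$, which has dimension $\le c$. By \ref{caso}, $tr.deg(a_1,\dots,a_r/C_r)\le c$. If $r>c$, some $a_j$ is algebraic over $C_r$ and the others, and by symmetry we may take $j=r$.
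\end{proof}

\begin{thm}\label{fields}
Let $k\subset K$ be fields on which $\si$ is the identity, with $K/k$ regular, and let $L\supset k$ be a difference field linearly disjoint from $K$ over $k$. Let $a$ be a tuple in $LK$ such that $M=K(a)_\si$ has finite transcendence degree over $K$, and put $E=M\cap L$. Then $\{\si^n(a):n\ge0\}$ is limited over $E$, and $EK$ is separably closed in $M$.
\end{thm}

\begin{proof}
Write each coordinate of $a$ as $\sum x_it_i/\sum y_it_i$, with $x_i,y_i\in L$ and $t=(t_i)$ a tuple in $K$. Applying $\si^n$ shows that the orbit of $(t,a)$ is limited over $L$. The field $k(t,a)_\si\subset L(t)$ is linearly disjoint from $K$ over $k(t)$, so it has finite transcendence degree over $k$. Also $LK\cap L\alg=L$. Proposition \ref{core} now shows that the orbit is limited over a subfield of $E$. Finally, $E$ is algebraically closed in $M$, so \ref{facts}(1) gives the second assertion.
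\end{proof}

In any model of ACFA containing $M$, Lemma \ref{internal}(2) shows that $tp(a/(EK)\alg)$ is almost internal to $\fix(\si)$. If $tp(a/K)$ is hereditarily orthogonal to $\fix(\si)$, this type is algebraic, and $M/EK$ is purely inseparable. Then $a\in LK\cap(EK)\perf\subset E\perf K$ by linear disjointness, which is the form of descent obtained in \cite[3.2]{CH2}.

\begin{cor}\label{geom}
Let $K/k$ be regular, and suppose that an iterate of $(V,\phi)\in AD_K$ is dominated by an object of $AD_k$. There are $(W,\theta)\in AD_k$ and a morphism $\pi:(V,\phi)\to(W,\theta)_K$, with geometrically irreducible generic fibre, on which the iterates of $\phi$ have bounded degree. If $\phi$ is cohomologically hyperbolic, or primitive with $\deg\phi>1$, then $\pi$ is purely inseparable.
\end{cor}

\begin{proof}
Let $L$ be the function field of the dominating object, so that $M=K(V)=K(a)\subset LK$. As in \ref{lgo}(1), the orbit of $a$ is limited over $L$. The proof of Theorem \ref{fields} applies with $E=\{x\in M:\si^n(x)\in L\hbox{ for all }n\}$, if $t$ is chosen so that $V$, $\phi$ and the dominating map are defined over $k(t)$. Since $EK\subset M$, the extension $E/k$ is finitely generated and regular; let $W$ be a model. The hyperbolic case is \ref{facts}(3). If $\dim W=0$, then $\deg\phi=1$ by Lemma \ref{internal}(1), which settles the primitive case.
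\end{proof}

For the rest of the paper, $k\subset K$ are algebraically closed.

\begin{para}{\bf Definition.}
We call $(V,\phi)$ an \emph{affine tower} over $(V_0,\phi_0)$ if there are difference fields
$$K(V_0)\perf=M_0\subset M_1\subset\dots\subset M_s=K(V)\perf\qquad(s\ge0)$$
with $M_i=M_{i-1}(v_i)\perf$ and $\si(v_i)=A_i(v_i)+b_i$. Here $v_i$ is a tuple of $m_i\ge1$ elements algebraically independent over $M_{i-1}$, $b_i$ is a tuple in $M_{i-1}$, and $A_i$ is an automorphism of $\mathbb G_a^{m_i}$ over $M_{i-1}$.
\end{para}

\begin{lem}\label{rigid}
Let $G$ be an algebraic group over $k$, and $H$ an algebraic subgroup of $G_K$ which is not conjugate to one defined over $k$. Then there is a subgroup $H'\supset H$ such that the variety $H'/H$ is a non-trivial vector group, on which $H'$ acts by automorphisms composed with translations.
\end{lem}

\begin{proof}
Conjugating $H$ and shrinking $G$, we may assume that no proper $k$-subgroup of $G$ contains a conjugate of $H$. Let $U$ be the largest connected normal unipotent subgroup of $G$.

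Suppose first that $U\not\subset H$. Filter $U$ by connected subgroups $U_i$, normal in $G$, with each $U_i/U_{i+1}$ a vector group. Take the last $U_i$ not contained in $H$, and put $H'=HU_i$. Then $H'/H$ is the vector group $U_i/(U_i\cap H)$, where the intersection is scheme-theoretic. On it $H$ acts by automorphisms and $U_i$ by translations, as required.

Suppose now that $U\subset H$; we derive a contradiction. Dividing by $U$, write $G^0=SG'$ as in \ref{groups}(3). Every $P_\lambda$ in $(G/S)_K$ is conjugate to one defined over $k$, so the image of $H$ lies in no proper $P_\lambda$. By \ref{groups}(4) and the minimality of $G$, we get $G=HS$. Hence $G'=[H^0,H^0]\subset H$, and $H\cap G^0=G'(H\cap S)$ is normal in $G$ (intersections are now reduced). It is defined over $k$, because a subgroup of a semi-abelian variety is the closure of its torsion points.

Dividing by this subgroup, we may assume that $G^0$ is semi-abelian and that $H$ is a complement to $G^0$, of finite order $n$. Since a complement exists over $K$, one exists over $k$. The group $H$ differs from it by a cocycle with values in $G^0(K)$. The class of this cocycle is killed by $n$, and $G^0(K)$ is divisible. So after conjugating $H$ the cocycle takes values in the $n$-torsion, which is $k$-rational. Then $H$ is defined over $k$, a contradiction.
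\end{proof}

\begin{thm}\label{main}
Let $(V,\phi)\in AD_K$ have no non-constant invariant rational function. The following are equivalent:
\begin{itemize}
\item[\rm(a)] some iterate $(V,\phi^n)$ is dominated by an object of $AD_k$;
\item[\rm(b)] $(V,\phi)$ has a limited generic orbit;
\item[\rm(c)] $(V,\phi)$ is constructibly isomorphic to $(P_K/H,\psi)$, where $P\to W$ is a principal bundle under an algebraic group $G$ and $\psi$ is a dominant constructible self-map of $P$ commuting with $G$, all defined over $k$, and $H$ is an algebraic subgroup of $G_K$.
\end{itemize}
When they hold, $(V,\phi)$ is an affine tower over some $(V_0,\phi_0)\in AD_k$.
\end{thm}

\begin{proof}
(a)$\Rightarrow$(b) is \ref{lgo}(1).

(c)$\Rightarrow$(a). Choose $n$ such that $\psi^n$ preserves a component $P_1$ of $P$, and put $L=k(P_1)\perf$. Then $K(V)\subset LK$, compatibly with $\si^n$. By linear disjointness there is a smallest field $N$ with $k\subset N\subset L$ and $K(V)\subset NK$, and it is finitely generated. The corresponding field for $\si^n(K(V))$ is $\si^n(N)$. So $\si^n(N)\subset N$, which gives (a).

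(b)$\Rightarrow$(c). Let $(V,\phi)$ be defined over $k(t)=k(T)\subset K$, and let $a,L$ be as in \ref{lgo}. Apply Proposition \ref{core} to $M=k(t,a)$, obtaining $E\subset M\cap L$. The fixed field of $E$ lies in $K\cap L=k$. So $E$ is linearly disjoint from $K$ over $k$, by \ref{caso}. Replacing $E,M$ by $E^{1/q},ME^{1/q}$, we may assume that $M/E$ is regular. Choose models $(\cV,\Phi)\to(W,\theta)$ of $M\supset E$ over $k$. There is an invariant map $\cV\to T$, and $\cV\to W\times T$ is dominant. By Lemma \ref{internal}(1), $\Phi$ induces a birational map $\Phi_w:\cV_w\to\cV_{\theta(w)}$ whenever $w\in W(\Omega)$ is generic over $k$.

View the elements of $C_r$ as functions on the $r$-th fibre power of $\cV$ over $W$. Let $w,w'$ be generic over $k$. Call a birational map $b:\cV_w\to\cV_{w'}$ over $\Omega$ \emph{admissible} if
$$c(b\xi_1,\dots,b\xi_r)=c(\xi_1,\dots,\xi_r)$$
as rational functions on $\cV_w^r$, for all $r$ and all $c\in C_r$. Admissible maps are closed under composition and inversion. They include the $\Phi_w$, and they commute with the maps to $T$.

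\smallskip\noindent{\bf Claim.} Admissible maps have bounded degree.

Take $r$ as in Lemma \ref{internal}(2). Each coordinate $x$ of $a_r$ satisfies a monic equation whose coefficients are rational in $a_1,\dots,a_{r-1}$ and finitely many $c\in C_r$. Let $\xi_1,\dots,\xi_r$ be independent generics of $\cV_w$ over a field of definition of $b$. Then $(b\xi_j)_j$ is generic over $k$ in the fibre power, so the equation holds there. Replace each $c(b\xi_1,\dots,b\xi_r)$ by $c(\xi_1,\dots,\xi_r)$, and regard $\xi_1,\dots,\xi_{r-1}$ as constants. We see that $x\circ b$ satisfies a monic equation of fixed degree, whose coefficients are functions of bounded degree on $\cV_w$. This proves the claim.

\smallskip
Fix $w_0\in W$ generic over $K$, and put $k'=k(w_0)\alg$ and $X=\cV_{w_0}$. By the claim, the admissible self-maps of $X$ form a type-definable group. By \ref{groups}(1) it is an algebraic group $G$ over $k'$. After a Frobenius twist of $G$ the action on $X$ is rational, and after a birational change of $X$ it is regular, with $X\to T$ an invariant morphism.

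The orbit of $w_0$ is Zariski dense in $W$, by \ref{caso}. The maps $\Phi^n:X\to\cV_{\theta^n(w_0)}$ are admissible. By compactness there is an admissible map $X\to\cV_w$ with $w$ generic over $k'$. The set $P_w$ of all such maps is thus a principal homogeneous space for $G$, definable over $k'(w)$. After shrinking $W$ and applying a Frobenius twist, it is the generic fibre of a principal $G$-bundle $P\to W$ over $k'$. The rule $b\mapsto\Phi_w\circ b$ defines a dominant constructible map $\psi:P\to P$ commuting with $G$. Evaluation $(b,\xi)\mapsto b(\xi)$ gives a constructible isomorphism
$$(P\times^GX,\ \psi\times{\rm id})\simeq(\cV,\Phi)$$
over $T$, as one checks on the fibre over $w$.

Taking fibres at $t$, we get $V\simeq P\times^GX_t$ over $K'=(k'K)\alg$. A $G$-invariant function on $X_t$ gives a $\phi$-invariant element of $K'(V)\perf$. This is constant, because generic orbits in $V$ are dense by \ref{caso}. So $X_t$ has a dense orbit. With $H$ the stabiliser of one of its points, we obtain (c) for the pair $k'\subset K'$.

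The existence over $K'$ of data with these properties, given by formulas of the same shape, is a first-order condition over $K$ on the parameters of $(G,P,\psi)$. These parameters lie in $k'$, which is free from $K$ over $k=k\alg$. So the condition is also satisfied by parameters from $k$. This proves (c), with $\dim W=tr.deg(E/k)$.

\smallskip
Finally assume (c). Lemma \ref{rigid} gives a sequence $H=H_0\subset H_1\subset\dots\subset H_s$, with each $H_{i+1}/H_i$ as in the lemma and $H_s$ conjugate to a $k$-subgroup. The map $P_K/H_i\to P_K/H_{i+1}$ is the bundle with fibre $H_{i+1}/H_i$ associated to the principal $H_{i+1}$-bundle $P_K$. Its generic fibre is therefore a torsor under a form of a vector group. Over a perfect field both the form and the torsor are trivial. As $\psi$ commutes with $H_{i+1}$, it maps fibres to fibres by isomorphisms of vector groups composed with translations. This gives the layers of the tower.

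The bottom field is $K(P_K/H_s)\perf=NK$, where $N$ is $\si$-stable and is the perfect hull of a function field over $k$. The difference field $N\cap K(V)$ is finitely generated over $k$ and has perfect hull $N$. We take for $(V_0,\phi_0)$ a model of it.
\end{proof}

\begin{cor}\label{hyp}
Let $(V,\phi)\in AD_K$ have a limited generic orbit. Assume either that $\phi$ is cohomologically hyperbolic, or that $V$ is not uniruled and $\phi$ has no non-constant invariant function. Then $(V,\phi)$ is constructibly isomorphic to an object of $AD_k$.
\end{cor}

\begin{proof}
In the first case \ref{facts}(3) shows that Theorem \ref{main} applies, and that $\dim W=\dim V$ in its proof. So $H\supset G^0$, and the tower has no layers. In the second case a layer would make $V$ uniruled.
\end{proof}

\section{Polarised dynamics}

We call $(X,f)$ \emph{polarised} if $X$ is projective, $f$ is a morphism, and $f^*\cL\simeq\cL^{d}$ for an ample $\cL$ and some $d\ge2$. Then $f$ is finite and $\lambda_i(f)=d^i$. We pass from birational to biregular descent by studying totally invariant divisors, as Cantat and Xie \cite{CX} do for conjugacies on $\mathbb P^2$.

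\begin{lem}\label{gauss}
Let $(W,\theta)\in AD_k$ and $N=k(W)$. Let $v$ be a divisorial valuation of $NK/K$ with $v\circ\si=dv$, where $d>1$. Then $v$ comes from a prime divisor on a normal model of $N$ over $k$.
\end{lem}

\begin{proof}
Let $c_1,\dots,c_r\in K$ be linearly independent over $k$. Choose a finitely generated $K_1\subset K$ containing them, over which $v$ is defined. The valuation ring $\cO$ of $v$ on $NK_1$ is essentially of finite type over $k$. Let $z$ be a uniformiser.

Let $\partial$ be a $k$-linear differential operator of order $l$ on $NK_1$. Some $z^j\partial$ preserves $\cO$, since the module of principal parts is finitely generated. It then maps $z^n\cO$ into $z^{n-l}\cO$ for all $n\in\mathbb Z$. So $v(\partial y)-v(y)$ is bounded below, for $y\ne0$.

There are Hasse derivatives $\partial_1,\dots,\partial_r$ of $K_1/k$ with $\det(\partial_jc_i)\ne0$. Extend them $N$-linearly. If $y=\sum c_ix_i$ with $x_i\in N$, then each $x_i$ is a fixed $K_1$-linear combination of the $\partial_jy$. Hence $v(y)\le\min v(x_i)+c$, with $c$ independent of the $x_i$. Apply this to $\si^n(y)$, divide by $d^n$ and let $n\to\infty$. We get $v(y)=\min v(x_i)$. So $v$ is the Gauss extension of its restriction to $N$, which is divisorial.
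\end{proof}

\begin{thm}\label{polar}
Let $(X,f)$ be polarised over $K$, with $X$ normal, and suppose that it has a limited generic orbit. Then there are a polarised $(X_0,f_0)$ over $k$ and a finite, surjective, purely inseparable morphism $(X_0,f_0)_K\to(X,f)$. If $(X,f)$ is birational to an object of $AD_k$, this can be taken to be an isomorphism.
\end{thm}

\begin{proof}
By Corollary \ref{hyp}, some finite purely inseparable difference field extension of $K(X)$ has the form $NK$, where $N$ comes from $AD_k$. The map $f$ lifts to a polarised endomorphism of the normalisation of $X$ in $NK$. So it suffices to prove the last assertion, with $K(X)=NK$.

A general specialisation of $(X,f)$ is a normal polarised model $W$ of $(N,\si)$ over $k$. For a normal model $Y$ of $NK/K$, let $\cD(Y)$ be the set of valuations given by its prime divisors. The map $f_*$ induced by $v\mapsto v\circ\si$ is surjective on divisorial valuations, taken up to scaling. The endomorphisms of $X$ and $W_K$ are finite, so $\cD(X)$ and $\cD(W_K)$ are each equal to their inverse image under $f_*$. The same then holds for the finite set $\Sigma=\cD(X)\setminus\cD(W_K)$. Hence $f_*$ permutes $\Sigma$, and for some $m$ each divisor $D\in\Sigma$ satisfies $(f^m)^*D=rD$ for an integer $r$. Intersecting with $((f^m)^*\cL)^{\dim X-1}$ gives $r=d^m$.

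By Lemma \ref{gauss}, applied to $\si^m$, all of $\Sigma$ can be extracted on a normal modification $W'$ of $W$ over $k$. Then $\cD(X)\subset\cD(W'_K)$. So the birational map $X\to W'_K$ is an open immersion outside a set of codimension $\ge2$.

Spread out to a flat projective family $\cX\to T$ of normal polarised systems, with $T$ smooth over $k$. We may assume that there is an open $\cU\subset\cX$, whose complement has codimension $\ge2$ in each fibre, with an equivariant open immersion $\cU\to W'\times T$. Fix $t_0\in T(k)$, with fibre $(X_0,f_0)$, and let $T_n$ be the $n$-th infinitesimal neighbourhood of $t_0$. Inside $W'\times T_n$ we have $\cU_{T_n}=\cU_{t_0}\times T_n$. By flatness and the normality of $X_0$, the structure sheaves of $\cX_{T_n}$ and $X_0\times T_n$ are the direct images of their restrictions to this open set. We get compatible isomorphisms $\cX_{T_n}\simeq X_0\times T_n$.

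By Grothendieck's existence theorem, they come from an isomorphism over $\Spec\widehat\cO_{T,t_0}$. It agrees formally along $\cU_{t_0}$ with the birational map $\cX\to X_0\times T$ obtained through $W'$, and so coincides with it. The equivariant birational map $X\to(X_0)_K$ thus becomes an isomorphism over an extension field, and is therefore an isomorphism.
\end{proof}

\begin{thm}\label{northcott}
Let $K_0$ be a function field over $k$, let $K=K_0\alg$, and let $(X,f)$ be polarised over $K_0$, with canonical height $\hat h$. For each $D\ge1$ there are $\eps>0$, integers $N,m\ge1$, and finitely many polarised $(X_j,f_j)$ over $k$, with finite, generically injective morphisms $\pi_j:(X_j,f_j)_K\to(X,f^m)_K$, such that
$$[K_0(x):K_0]\le D\ \hbox{ and }\ \hat h(x)<\eps\quad\Longrightarrow\quad f^N(x)\in\bigcup\nolimits_j\pi_j(X_j(k)).$$
In particular these points have canonical height $0$.
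\end{thm}

\begin{proof}
Heights are taken with respect to an ample divisor on a normal projective model of $K_0$. Let $S_\eps$ be the set of points of degree $\le D$ with $\hat h<\eps$. Its closure $Y$ is independent of $\eps$ for small $\eps$, and $f(Y)\subset Y$. Choose $N$ such that $Z=f^N(Y)$ satisfies $f(Z)=Z$, and $m$ such that $f^m$ preserves each component $Z_j$ of $Z$. Since $f^N(S_\eps)\subset S_{d^N\eps}$, the set $S_\eps\cap Z_j$ is dense in $Z_j$ for every $\eps$.

The difference between $\hat h$ and a Weil height is bounded. So $(Z_j,f^m)$ has a limited generic orbit, by \ref{lgo}(2). Theorem \ref{polar}, applied to its normalisation, gives $\pi_j:(X_j)_K\to Z_j$.

Let $h_j$ be the height on $X_j(K)$ given by a very ample power of the polarisation over $k$. It satisfies $h_j\circ f_j=d^mh_j$. As $\pi_j^*\cL$ is ample, $h_j\le c\,\hat h\circ\pi_j+O(1)$, and iteration removes the bounded term. For $x\in S_\eps$ write $f^N(x)=\pi_j(y)$. Then $h_j(y)\le cd^N\eps$, and the degree of $y$ over $K_0$ is at most some $D'$ independent of $x$ and $\eps$. A point of degree $\le D'$ outside $X_j(k)$ has height at least $1/D'$. So $y\in X_j(k)$ once $\eps$ is small.
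\end{proof}

\begin{para}\label{sharp}{\bf Remarks.}

(1) If no periodic subvariety of positive dimension is the image of a constant system as above, then $S_\eps$ is finite for small $\eps$.

(2) Affine layers do occur. In \cite[3.5]{CH2}, a translation with dense orbits on a $\mathbb G_a$-extension of a constant abelian variety is dominated by a constant system, and is not isotrivial.

(3) The last assertion of Theorem \ref{main} fails if there are invariant functions. In characteristic $0$, take the identity map of a non-isotrivial smooth cubic threefold. It is dominated by $(\mathbb P^3,{\rm id})$. By \cite{CG} the cubic is not birational to a variety over $k$.
\end{para}

\begin{para}\label{example}{\bf Example.}
{\em A separable endomorphism of $\mathbb P^2$ over $k(t)$ whose $k(t)$-points of height $0$ are dense, and which is not birationally isotrivial.}

\smallskip\noindent
The construction is an additive analogue of Moret-Bailly's pencil \cite{MB}. Let $k$ have characteristic $p>0$, put $s=t-t^p$, and define
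$$g(y,z)=(y^p+y,\ z^p+z),\qquad\pi(y,z)=(y^p,\ z+ty),$$
$$f_s(u,w)=(u^p+u,\ w^p+w+su).$$
Then $f_s\circ\pi=\pi\circ g$. The map $f_s$ is \'etale on $\mathbb A^2$, and extends to an endomorphism of $\mathbb P^2$ of algebraic degree $p$. The set $\pi(k^2)$ is dense, stable under $f_s$ and of bounded height, so its points have canonical height $0$.

Suppose that $f_s$ were birationally isotrivial over $K=k(t)\alg$. By the last assertion of Theorem \ref{polar}, it would be conjugate under ${\rm PGL}_3(K)$ to $f_{s'}$ for every image $s'$ of $s$ under $\Aut(K/k)$. A conjugacy preserves the line at infinity, which is the ramification locus, so it has the form $x\mapsto Ax+b$. Comparing terms of degree $p$ gives $A\in{\rm GL}_2(\mathbb F_p)$. Comparing linear terms gives
$$A\begin{pmatrix}1&0\\ s&1\end{pmatrix}A^{-1}=\begin{pmatrix}1&0\\ s'&1\end{pmatrix}.$$
This allows only finitely many $s'$, a contradiction.
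\end{para}

\end{document}
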